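\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\wick}[1]{{:}#1{:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Polynomial mixing at all scales for the $P(\Phi)_2$ fields}
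\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the pure phases of the $P(\Phi)_2$ model are polynomially mixing, uniformly over scales, for every polynomial interaction. Any event in a disc of radius $r\geq1$ is independent of the field in a half-plane at distance $t$, up to an error $C(r/t)^{\delta}$. The constants are locally uniform in the polynomial, so the bound holds at and near all critical, multicritical and coexistence points. It follows that truncated correlations always decay at least like a power, that limits of pure phases are pure, and that the level loops of the field decorrelate at every scale. The proof uses no small parameter and no correlation inequality. We show that slow mixing would produce a holomorphic current, whose existence forces a central charge of at least $1$, and that the interaction makes the central charge strictly smaller than $1$.
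\end{abstract}

\section{Introduction}

\subsection{Main results}

The planar Gaussian free field (GFF) has level lines, which are described by SLE$_4$ and CLE$_4$ \cite{SS,ASW}. Papon \cite{Papon} constructed the level lines of the massive GFF by reweighting these couplings, and asked about the same construction for interacting fields. The basic examples are the $P(\Phi)_2$ fields, formally given by
\begin{equation}\label{formal}
\nu(dh)\propto\exp\bigg(-\int_{\mathbb C}\frac12|\nabla h(z)|^2+\wick{V(h(z))}\,dz\bigg)dh,
\end{equation}
where $V$ is a polynomial. In a bounded region, such a field is absolutely continuous with respect to the GFF, and this determines its geometry at small scales. It says nothing about large scales, where the field may undergo phase transitions. The first thing one needs there is a quasi-independence estimate. To be of use for level lines, it should apply to arbitrary events, and it should be uniform in the scale.

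Exponential decay of correlations is known at weak coupling \cite{GJS}, in a strong external field \cite{Spencer}, in low temperature regimes \cite{Imbrie}, and for quartic $V$ in a non-zero external field \cite{GRS3}. It fails at critical points. For critical planar random-cluster models, scale-invariant mixing is derived from Russo--Seymour--Welsh (RSW) estimates \cite{DST}. These rest on duality and on the fact that an open circuit induces the maximal boundary condition, and \eqref{formal} has neither property. For a general $V$, the phase diagram is unknown, and it is expected to contain multicritical points of high order \cite{ZamLG}. To our knowledge, no rate of decay was known in this generality, even for the two-point function.

Our main result gives scale-invariant mixing everywhere in the phase diagram. By a \emph{state} with potential $V$, we mean a Euclidean invariant and reflection positive solution of the integration by parts formula for \eqref{formal} that satisfies the chessboard estimate with some constants $(M,p)$; see Definition \ref{def_state}. States exist for every $V$, with constants that are locally uniform in $V$ \cite{FS}. A \emph{pure phase} is a state for which the $\sigma$-field $\cI$ of translation invariant events is trivial. We write $\cF(O)$ for the $\sigma$-field generated by the field in an open set $O$.

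\begin{theorem}\label{thm_main}
Let $\cV$ be a compact set of real polynomials of even degree $d\geq4$ with positive leading coefficient, and let $M,p\in[1,\infty)$. There exist $\delta,C>0$ such that the following holds for every state $\nu$ with potential in $\cV$ and constants $(M,p)$. Let $1\leq r\leq t$, let $F$ be bounded and $\cF(B(z,r))$-measurable, and let $\HH$ be an open half-plane at distance $t$ from $z$. Then
\begin{equation}\label{main}
\big\|\EE[F\mid\cF(\HH)]-\EE[F\mid\cI]\big\|_{L^2(\nu)}\leq C\Big(\frac rt\Big)^{\delta}\|F\|_\infty .
\end{equation}
In particular, if $\nu$ is a pure phase, then for all events $E\in\cF(B(z,r))$ and $E'\in\cF(\HH)$,
\begin{equation}\label{main_events}
|\nu(E\cap E')-\nu(E)\nu(E')|\leq C\Big(\frac rt\Big)^\delta .
\end{equation}
\end{theorem}

From now on, $\cV$, $M$ and $p$ are fixed, and all states are as in Theorem \ref{thm_main}. A first consequence is that correlations never decay more slowly than a power.

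\begin{corollary}\label{cor_power}
Let $f$ be a test function. There exists $C_f$ such that in every pure phase, for $|z|\geq1$,
\[
\big|\operatorname{Cov}\big(h(f),h(f(\cdot-z))\big)\big|\leq C_f|z|^{-\delta/2}.
\]
The same holds for all Wick powers of $h$.
\end{corollary}

The uniformity in $V$ constrains the phase diagram.

\begin{corollary}\label{cor_closed}
If a sequence of pure phases, with possibly different potentials in $\cV$, converges in finite-dimensional distributions, then the limit satisfies \eqref{main_events}. In particular, it is ergodic.
\end{corollary}

Thus long-range order cannot appear in a limit of pure phases. For example, take an even polynomial of any degree and approach a symmetry-breaking transition from the disordered side. Every limit is then a symmetric pure phase with power-law decay of correlations. If the magnetization jumps at the transition, this phase must coexist with the ordered ones.

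Let us return to level lines. Assume that $\nu$ is absolutely continuous with respect to the massive GFF on bounded sets, as is any Gibbs measure. In a disc $B$, write $h$ as the sum of a harmonic function and a field $h^B$ with zero boundary values. The law of $h^B$ is absolutely continuous with respect to that of the Dirichlet GFF in $B$. Hence $h^B$ determines a collection $\Gamma_B$ of nested labelled loops through the GFF--CLE$_4$ coupling \cite{ASW}. This is the interacting counterpart of the massive CLE$_4$ of \cite{Papon}. Below, $\tau_rF$ is the translate of $F$ by $r$.

\begin{corollary}\label{cor_loops}
Let $\nu$ be such a pure phase and let $r\geq1$.
\begin{enumerate}[label=(\roman*)]
\item If $B$ and $B'$ are discs of radius $r$ whose centres are at distance $t\geq2r$, then any event for $\Gamma_B$ and any event for $\Gamma_{B'}$ have covariance at most $C(r/t)^\delta$ in absolute value.
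\item If $F$ is real and $\cF(B(0,r))$-measurable with $|F|\leq1$, then $\operatorname{Var}(F)\leq C\|F-\tau_rF\|_{L^2(\nu)}^{2\delta/(2+\delta)}$.
\end{enumerate}
\end{corollary}

Part (ii) is in the spirit of an RSW upper bound. It shows that any centred sign read off from the field in a disc differs from the sign in a neighbouring, overlapping disc with a probability that is bounded below uniformly in the scale.

\begin{remark}
The condition $r\geq1$ cannot be dropped. At small scales $h$ is a GFF with a large zero mode. Hence, for fixed $t/r$, its averages over two discs of radius $r$ at distance $t$ have the same sign with probability tending to $1$ as $r\to0$. Theorem \ref{thm_main} shows that this behaviour can never return at larger scales, however $V$ is tuned.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{thm_main}}

Reflection positivity provides a Hilbert space with a Hamiltonian $H$. We measure the size of an observable $A$ at scale $t$ by the operator norm of $A[t]=e^{-tH}Ae^{-tH}$. If $A$ has spin $s$ under rotations, a Lorentz boost shows that $t^{|s|}\|A[t]\|$ is non-increasing (Section \ref{sec_boost}). This takes care of all the angular modes of $F$ except the rotation invariant one. The derivative $J$ of that mode has spin $1$, so $\|J[t]\|=O(1/t)$, which just fails to be integrable. The task is to improve this to $O(t^{-1-\delta})$.

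For the massless GFF and $J=i\partial h$, no improvement is possible. To distinguish $\nu$ from the GFF, we use its stress-energy tensor $T$. In Section \ref{sec_T}, we show that the central charge, read off from the two-point function of $T$, is at most $1-\kappa$ in every vector of small energy.

Suppose that $t\|J[t]\|$ stays within a factor $2$ over longer and longer ranges of scales. In Section \ref{sec_gap}, we pass to a limit and apply an infinite boost, after which $J$ and $T$ have meromorphic correlation functions. Their leading singularities can be computed. The Cauchy--Schwarz inequality for $T$ and $J^2$ then shows that the central charge is at least $1$, a contradiction.

Working with operator norms is essential. A two-point function may be dominated by rare events, and then it does not control the higher correlations that the argument needs. The price is that we must treat arbitrary vectors of bounded energy, in which the direction of time cannot be rotated. Proposition \ref{prop_local} overcomes this.

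Several ideas come from elsewhere. The decrease of the central charge is Zamolodchikov's $c$-theorem \cite{Zam}. Our version is close to its spectral form \cite{CFL}, and the monotonicity of the two-point function of $T$ itself was noted in \cite{HM}. That a current forces $c\geq1$ is the Sugawara--coset argument of conformal field theory \cite{GKO}. The use of positivity to determine the singularities of chiral fields goes back to L\"uscher and Mack \cite{LM}.

The closest rigorous work is that of Duch \cite{Duch}. He uses integration by parts to represent the traceless part of the stress-energy tensor of $\Phi^4_2$ by local random variables, and deduces rotational invariance from the Ward identity. Our construction of $T$ follows the same principle, but we also need the trace and the short-distance asymptotics. Analytic continuation in the rotation angle, which underlies Proposition \ref{prop_local}, has also been used to prove rotational invariance; see the introduction of \cite{Duch}.

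\subsection{Open problems}

\begin{enumerate}[leftmargin=*]
\item Our $\delta$ comes from a compactness argument and is not explicit. The Landau--Ginzburg picture \cite{ZamLG} suggests that the worst exponent in degree $d=2(m-1)$ is $3/(2m(m+1))$. Is this correct?
\item Can the half-plane in Theorem \ref{thm_main} be replaced by the complement of $B(z,t)$? Do the level lines of a critical $P(\Phi)_2$ field satisfy RSW estimates, and converge to SLE curves at large scales?
\item Beyond Euclidean invariance and reflection positivity, the model enters only through Lemma \ref{lem_bounded} and Proposition \ref{prop_T}. Do their analogues hold for sine-Gordon potentials with several frequencies, or for exponential potentials?
\item What happens for fields with $N\geq2$ components? The bound on the central charge becomes $c<N$, which does not exclude currents.
\end{enumerate}

\section{Background}

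\subsection{States of the $P(\Phi)_2$ model}

Let $\mu$ be the law of the massive GFF on $\mathbb C$ with covariance $(1-\Delta)^{-1}$, and let $G(z)=-\frac1{2\pi}\log|z|$. Fix a smooth radial probability density $\rho$ with compact support in $B(0,1)$. Set $\rho_r=r^{-2}\rho(\cdot/r)$ and $h_r=\rho_r*h$. Wick products are defined by the generating function
\[
\wick{e^{h(f)}}=\exp\Big(h(f)-\frac12\int f\,(G*f)\Big).
\]
For a polynomial $W$, we write $\wick{W}(k)=\lim_{\epsilon\to0}\int k(z)\,\wick{W(h_\epsilon(z))}\,dz$. The covariance of $\mu$ differs from $G$ by a continuous function, so this differs from the usual Wick ordering only by a change of the lower order coefficients of $W$. Powers of $G$ are locally integrable. Hence hypercontractivity \cite{Simon} gives, for $q<\infty$ and $k$ supported in a unit disc,
\begin{equation}\label{wickbound}
\|\wick{W}(k)\|_{L^q(\mu)}\leq C_{q,W}\|k\|_{L^{3/2}}.
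\end{equation}

An observable is a complex random variable. It is \emph{supported} in $O$ if it is $\cF(O)$-measurable. A \emph{cylinder} observable $X$ is a smooth function of finitely many $h(f)$, $f\in C_c^\infty$, with polynomially bounded derivatives. We denote its functional derivative by $DX(z)$ and its derivative in the direction $k$ by $D_kX$. Set
\[
\tau_zX(h)=X(h(\cdot+z)),\qquad R_\alpha X(h)=X(h(e^{i\alpha}\cdot)),\qquad\theta X(h)=\overline{X(h\circ\sigma)},\quad\text{where }\sigma(z)=-\bar z .
\]
We also write $X(z)$ for $\tau_zX$. We say that $X$ has \emph{spin} $s\in\mathbb Z$ if $R_\alpha X=e^{is\alpha}X$. Note that $\theta$ preserves the spin.

\begin{definition}\label{def_state}
A probability measure $\nu$ on $\mathcal S'(\mathbb R^2)$, with expectation $\EE$, is a state with potential $V$ and constants $(M,p)$ if the following conditions hold.
\begin{enumerate}[label=(A\arabic*)]
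\item $\nu$ is invariant under isometries, and $\EE[\theta Y\cdot Y]\geq0$ for all $Y\in L^2(\nu)$ supported in $\{\Re z>0\}$.
\item If $F_1,\dots,F_n$ are supported in distinct unit squares of the grid $\mathbb Z^2$, then $\EE\prod_i|F_i|\leq\prod_i\big(M\|F_i\|_{L^p(\mu)}\big)$.
\item For $k\in C_c^\infty$ and cylinder $X$, we have $\EE[D_kX]=\EE[(h(-\Delta k)+\wick{V'}(k))X]$.
\end{enumerate}
\end{definition}

By (A2), convergence in all $L^q(\mu)$ implies convergence in all $L^q(\nu)$ for observables supported in a unit square. Thus Wick powers are defined under $\nu$, and \eqref{wickbound} also holds in $L^q(\nu)$.

These properties are classical; see \cite{GJ,Simon} for background. For every $V$, Fr\"ohlich and Simon \cite{FS} constructed the plus and minus states and proved that they are ergodic Gibbs measures satisfying (A1). They obey (A3) and the chessboard estimate \cite{FS}, namely $\EE\prod_i|F_i|\leq\prod_i e^{\mathfrak p(F_i)-\mathfrak p(1)}$. Here $\mathfrak p(F)$ is the pressure of the model with a reflected copy of $|F|$ inserted in every square. Let $I$ be the integral of $\wick{V(h)-h^2/2}$ over a unit square. The checkerboard theorem \cite{GRS} gives $e^{\mathfrak p(F)}\leq\|Fe^{-I}\|_{L^{p_0}(\mu)}$ for a universal $p_0$, and Jensen's inequality gives $\mathfrak p(1)\geq-\int I\,d\mu$. So (A2) holds with $p=2p_0$ and with $M$ locally bounded in $V$.

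\subsection{The Osterwalder--Schrader Hilbert space}

Let $\cH$ be the Hilbert space obtained from the form $\langle[Y'],[Y]\rangle=\EE[\theta Y'\cdot Y]$ of (A1). Note that $\|[Y]\|\leq\|Y\|_{L^2(\nu)}$. We use the reconstruction theorem in the following form \cite{FOS,KL}.

\begin{proposition}\label{prop_OS}
There are commuting self-adjoint operators $P,\bar P\geq0$ and a strongly continuous unitary group $(U(u))_{u\in\mathbb R}$ on $\cH$ such that
\[
[\tau_zY]=e^{-zP-\bar z\bar P}[Y]\quad(\Re z\geq0),\qquad U(u)PU(-u)=e^uP,\qquad U(u)\bar PU(-u)=e^{-u}\bar P .
\]
If $Y$ is supported in a relatively compact subset of $\{\Re z>0\}$, then $u\mapsto U(u)[Y]$ extends holomorphically to a strip around $\mathbb R$, and $U(i\alpha)[Y]=[R_\alpha Y]$ for small real $\alpha$.
\end{proposition}

The operators $U(u)$ are the boosts, and $H=P+\bar P$ is the Hamiltonian. A vector has \emph{energy at most $E$} if it lies in the spectral subspace $\{H\leq E\}$. The space $\cD$ of vectors of bounded energy is dense. The boost $U(u)$ multiplies the energy bound by at most $e^{|u|}$.

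\subsection{Observables as forms}

Call an observable \emph{admissible} if it is a finite product of factors of two kinds: bounded observables supported in a disc, and elements of $\bigcap_{q<\infty}L^q(\mu)$ supported in a disc of radius $1/2$. For admissible $X$ supported in $\{|\Re z|<t\}$, define
\[
X[t]\,[Y]=[\tau_tX\cdot\tau_{2t}Y],
\]
where $Y$ has finite moments of all orders and is supported in $\{\Re z>0\}$.

\begin{lemma}\label{lem_bounded}
\begin{enumerate}[label=(\roman*)]
\item If $X$ is bounded, then $\|X[t]\|\leq\|X\|_\infty$.
\item If $X\in\bigcap_{q<\infty}L^q(\mu)$ is supported in $B(0,1/2)$, then $\|X[1]\|\leq M\|X\|_{L^p(\mu)}$.
\item For every admissible $X$, we have $\sup_\alpha\|(R_\alpha X)[t]\|<\infty$ for $t$ large enough.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the method of multiple reflections \cite{GJ}. The formal adjoint of $S=X[t]$ is $S^*=(\theta X)[t]$. For bounded $Y$ and $m$ a power of $2$, repeated use of the Cauchy--Schwarz inequality gives
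\[
\|S[Y]\|^2\leq\|[Y]\|^{2-2/m}\langle[Y],(S^*S)^m[Y]\rangle^{1/m}\leq\|[Y]\|^{2-2/m}\Big(\|Y\|_\infty^2\,\EE\prod_{k=1}^{2m}|X_k|\Big)^{1/m}.
\]
Here the $X_k$ are alternately translates of $\theta X$ and of $X$, spaced by $2t$. Letting $m\to\infty$ proves (i) and, by (A2), also (ii). For (iii), take $t$ to be a large integer. Use H\"older's inequality to separate the factors of $X$ and the two parities of $k$, and apply (A2) to each of the resulting products.
\end{proof}

An admissible $X$ thus defines a sesquilinear form on $\cD$ by $\langle\Psi',X\Psi\rangle=\langle e^{tH}\Psi',X[t]e^{tH}\Psi\rangle$, which does not depend on the large number $t$. The following properties are immediate from the definition.
\begin{itemize}
\item The form is determined by the numbers $\EE[\theta Y'\cdot X\cdot Y]$, for bounded $Y,Y'$ supported far to the right.
\item The adjoint form is that of $\theta X$, and $X(z)=e^{-zP-\bar z\bar P}Xe^{zP+\bar z\bar P}$.
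\item The form of a product of observables supported in disjoint vertical strips is the composition of their forms, ordered from left to right.
\end{itemize}
We write $X[a,b]=e^{-aP-b\bar P}Xe^{-aP-b\bar P}$, so that $X[t]=X[t,t]$.

\section{Energy bounds via boosts}\label{sec_boost}

This section contains two scale-invariant bounds that follow from rotational invariance. The first concerns a single observable and the second concerns products.

\subsection{Spin and decay}

\begin{lemma}\label{lem_entire}
Let $X$ be admissible and let $\Psi,\Psi'\in\cD$. Then
\[
f(u+i\alpha)=\langle U(-u)\Psi',(R_\alpha X)\,U(-u)\Psi\rangle
\]
is an entire function, and $|f(u+i\alpha)|\leq C\exp(Ce^{|u|})$ for some $C=C(X,\Psi,\Psi')$.
\end{lemma}

\begin{proof}
Fix $t$ as in Lemma \ref{lem_bounded}(iii). That lemma gives the growth bound. Together with the continuity of rotations in $L^2(\nu)$, it also shows that $f$ is continuous in $\alpha$. Let $X_s=\frac1{2\pi}\int_0^{2\pi}e^{-is\alpha}R_\alpha X\,d\alpha$. This observable has spin $s$, and $X_s[t]$ is bounded. We claim that, as forms on $\cD$,
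\begin{equation}\label{covariance}
U(u)X_sU(-u)=e^{su}X_s .
\end{equation}

Fix $u_0>0$ and $\Lambda>2te^{u_0}$. Let $Y,Y'$ be bounded and supported in a relatively compact subset of $\{\Re z>0\}$. The vector
\[
\xi(w)=e^{tH}e^{-\Lambda(e^wP+e^{-w}\bar P)}U(w)[Y]
\]
is holomorphic for $|\Re w|<u_0$ and small $|\Im w|$. Define $\xi'$ from $Y'$ in the same way, and put $g(w)=\langle\xi'(\bar w),X_s[t]\xi(w)\rangle$. By rotational invariance,
\[
g(i\alpha)=\EE[R_\alpha\theta\tau_\Lambda Y'\cdot X_s\cdot R_\alpha\tau_\Lambda Y]=e^{-is\alpha}g(0).
\]
Hence $g(u)=e^{-su}g(0)$ for $|u|<u_0$. For real $u$, we have $\xi(u)=e^{tH}U(u)e^{-\Lambda H}[Y]$, which depends continuously on $[Y]$. The vectors $[Y]$ are dense and $\cD\subset e^{-\Lambda H}\cH$, so \eqref{covariance} follows.

Consequently, the $s$-th Fourier coefficient of $\alpha\mapsto f(u+i\alpha)$ has the form $c_se^{su}$. For each $u$, these coefficients are bounded in $s$. Thus $\sum_sc_se^{sw}$ converges locally uniformly on $\mathbb C$, and its sum is $f(w)$.
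\end{proof}

\begin{lemma}\label{lem_spin}
Let $A$ be admissible of spin $s$. If $ab\geq t^2$, then
\[
\|A[a,b]\|\leq(t/a)^{s}\|A[t]\|\quad\text{and}\quad\|A[a,b]\|\leq(t/b)^{-s}\|A[t]\|.
\]
In particular, $t^{|s|}\|A[t]\|$ is non-increasing in $t$.
\end{lemma}

\begin{proof}
By \eqref{covariance}, $U(u)A[t]U(-u)=e^{su}A[e^ut,e^{-u}t]$. Moreover, $\|A[a,b]\|$ is non-increasing in $a$ and in $b$, because $P,\bar P\geq0$. Take $e^u=a/t$ or $e^u=t/b$.
\end{proof}

\subsection{Products of observables}

Composing the operators $A_i[t]$ bounds a product $\prod_iA_i(z_i)$ in terms of the horizontal distances between the points. The next result replaces these by the Euclidean distances. For $z_1,\dots,z_n\in B(0,R)$, set $d_i=\min(R,\min_{k\neq i}|z_i-z_k|)$.

\begin{proposition}\label{prop_local}
Let $A_1,\dots,A_n$ be admissible and supported in $B(0,t_0)$, with spins $s_i$, and set $N_i=t_0^{|s_i|}\|A_i[t_0]\|$. There is a constant $C_n$, depending only on $n$, with the following property. If $\min_id_i\geq C_nt_0$ and $\Psi,\Psi'$ are unit vectors of energy at most $E$, then
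\[
\Big|\Big\langle\Psi',\prod_iA_i(z_i)\,\Psi\Big\rangle\Big|\leq C_ne^{12RE}\prod_iN_id_i^{-|s_i|}.
\]
\end{proposition}

\begin{proof}
Let $f$ be the function of Lemma \ref{lem_entire} for $X=\prod_iA_i(z_i)$. Up to a phase, $R_\alpha X$ equals $\prod_iA_i(e^{i\alpha}z_i)$. If $c=c(n)\in(0,1)$ is small, there are angles $\alpha_+\in[\pi/8,\pi/4]$ and $\alpha_-\in[-\pi/4,-\pi/8]$ such that
\[
|\Re(e^{i\alpha_\pm}(z_i-z_k))|\geq2c|z_i-z_k|\quad\text{for all }i,k,
\]
since each pair excludes a set of angles of measure $O(c)$. For these two angles, the open vertical strips of half-width $cd_i$ around the rotated points are disjoint. We compose the operators $A_i[cd_i]$, and Lemma \ref{lem_spin} gives
\[
|f(u+i\alpha_\pm)|\leq N\exp(4REe^{|u|}),\qquad N=\prod_iN_i(cd_i)^{-|s_i|}.
\]
The exponential accounts for the two unbounded translations at the ends of the product.

On these two lines, $\Re(e^w+e^{-w})\geq e^{|u|}/\sqrt2$. Hence $f(w)\exp(-6RE(e^w+e^{-w}))$ is bounded by $N$ on the boundary of the strip $\alpha_-\leq\Im w\leq\alpha_+$. This strip has width at most $\pi/2$, and in it the function is $O(\exp(Ce^{|u|}))$. By the Phragm\'en--Lindel\"of principle, the bound $N$ holds throughout the strip, whatever the value of $C$. Now take $w=0$.
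\end{proof}

\section{The central charge at low energy}\label{sec_T}

We now introduce the stress-energy tensor and show that the interaction lowers its central charge.

\subsection{The stress-energy tensor}

Formally, the components of the tensor are $T=-2\pi(\partial h)^2$, its complex conjugate $\bar T$, and the trace $\Theta=\wick{\pi V(h)+V''(h)/8}$. These are not random variables. However, they can be represented by random variables $T_r$ and $\Theta_r$ that have the same correlations with everything outside $B(0,2r)$. The next proposition is proved in the Appendix.

\begin{proposition}\label{prop_T}
For $0<r\leq1/8$, there are $\theta$-invariant observables $T_r,\Theta_r\in\bigcap_{q<\infty}L^q(\mu)$, supported in $B(0,2r)$ and of spins $2$ and $0$ respectively. With $T=T_{1/8}$ and $\Theta=\Theta_{1/8}$, they have the following properties, uniformly over states.
\begin{enumerate}[label=(\roman*)]
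\item The forms of $T_r$ and $\Theta_r$ do not depend on $r$, and $\|T[1]\|+\|\bar T[1]\|+\|\Theta[1]\|\leq C$.
\item As forms on $\cD$, $[\bar P,T]+[P,\Theta]=0$.
\item Let $A$ be bounded, of spin $s$ and supported in $B(0,\varrho-1)$. Let $X\in L^2(\nu)$ be supported in $\{|z|>\varrho+1\}$. Then, with $z=\varrho e^{i\alpha}$,
\[
\frac1{2\pi}\int_0^{2\pi}\EE\big[(z^2T(z)-\bar z^2\bar T(z))AX\big]d\alpha=s\,\EE[AX].
\]
\item Let $v_d$ be the leading coefficient of $V$. As $t\to0$, in operator norm,
\[
(2t)^4\big(T_{t/2}(-t)T_{t/2}(t)\big)[1]\to\tfrac12e^{-2H},\qquad G(2t)^{-d}\big(\Theta_{t/2}(-t)\Theta_{t/2}(t)\big)[1]\to d!\,(\pi v_d)^2e^{-2H}.
\]
\end{enumerate}
\end{proposition}

\subsection{A strict bound}

In a conformal field theory of central charge $c$, one has $(2t)^4\|e^{-tH}T\Psi\|^2=c/2$ when $\Psi$ is the vacuum. So (iv) says that $c=1$ at short distances. At distances of order one, the corresponding quantity is strictly smaller.

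\begin{proposition}\label{prop_c}
There exist $\kappa,\eta\in(0,1)$ such that the following holds in every state. If $ab\geq1$ and $\Psi$ lies in the spectral subspace $\{aP+\bar P/a\leq\eta\}$, then
\[
(2a)^4\|e^{-aP-b\bar P}T\Psi\|^2\leq\frac{1-\kappa}2\|\Psi\|^2.
\]
\end{proposition}

\begin{proof}
By monotonicity in $b$ and \eqref{covariance}, it is enough to treat $a=b=1$. If the statement fails, there are states $\nu_j$ and unit vectors $\Psi_j$, with energy tending to $0$, such that $\liminf_j\|e^{-H}T\Psi_j\|^2\geq1/32$.

For $A\in\{T,\Theta\}$, define a measure $m_j^A$ on $[0,\infty)^2$ by $\|g(P,\bar P)A\Psi_j\|^2=\int|g|^2dm_j^A$, for continuous $g$ with compact support. Set
\[
L_j^A(a,b)=\int e^{-2ax-2by}\,m_j^A(dx,dy).
\]
For $\Psi\in\cD$ and $t\leq1/4$, we have
\[
\|e^{-tH}A\Psi\|^2=\langle e^{-tH}\Psi,A_{t/2}(-t)A_{t/2}(t)e^{-tH}\Psi\rangle .
\]
Indeed, for $\Psi=[\tau_2Y]$ both sides equal $\|[\tau_t(A_{t/2}\tau_2Y)]\|^2$, and the general case follows by density. Boosted by any fixed amount, the vectors $\Psi_j$ still have energy tending to $0$. Hence \eqref{covariance} and Proposition \ref{prop_T}(iv), with $t=\sqrt{ab}$, show that $L_j^A(a,b)$ is bounded in $j$ when $ab$ is small. By monotonicity, this is then true for all $a,b>0$. Along a subsequence, the measures $m_j^A$ therefore converge vaguely to measures $m^A$, and $L_j^A$ converges to the finite Laplace transform $L^A$ of $m^A$. The same asymptotics give
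\begin{equation}\label{UV}
(2a)^4L^T(a,b)\to\frac12\quad\text{and}\quad L^\Theta(a,b)\to\infty\qquad\text{as }ab\to0.
\end{equation}

Letting $b\to0$, we get $\int e^{-2x}dm^T=1/32\leq L^T(1,1)$. Thus $m^T$ is supported on $\{y=0\}$. Next, let $g=g(P,\bar P)$ be as above. Parts (i) and (ii) of Proposition \ref{prop_T} give
\[
g\bar PT\Psi_j+gP\Theta\Psi_j=gT\bar P\Psi_j+g\Theta P\Psi_j\to0 .
\]
Hence $x^2m^\Theta=y^2m^T=0$. It follows that $L^\Theta(a,1)=L^\Theta(1,1)<\infty$ for all $a>0$, which contradicts \eqref{UV}.
\end{proof}

\section{Absence of holomorphic currents}\label{sec_gap}

The aim of this section is the following improvement of Lemma \ref{lem_spin} for spin one.

\begin{theorem}\label{thm_gap}
There exists $K\geq2$ such that the following holds in every state. If $t\geq1$ and $J=\theta J$ is a bounded observable of spin $1$ supported in $B(0,t)$, then
\[
K\|J[Kt]\|\leq\frac12\|J[t]\| .
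\]
\end{theorem}

We argue by contradiction. Throughout the section, we assume that for each integer $j\geq2$ the inequality fails with $K=j$, for some $\nu_j$, $t_j$ and $J_j$.

\subsection{The limit under an infinite boost}

In the $j$-th model, we take $\ell_j=jt_j$ as the unit of length. That is, we multiply $P$ and $\bar P$ by $\ell_j$, and $T$ and $\bar T$ by $\ell_j^2$. We also multiply $J_j$ by a positive constant so that $\|J_j[1]\|=1$ in the new units. The three observables are now supported in $B(0,1/j)$, and $\|J_j[1/j]\|\leq2j$. By Lemma \ref{lem_spin} and Proposition \ref{prop_T}(i),
\begin{equation}\label{scaled}
\|J_j[a,b]\|\leq2a^{-1},\qquad\|T_j[a,b]\|\leq Ca^{-2},\qquad\|\bar T_j[a,b]\|\leq Cb^{-2}\qquad\text{for }ab\geq j^{-2}.
\end{equation}
Here and below, the index $j$ refers to the model.

Form the ultraproduct of the Hilbert spaces $\cH_j$ along a free ultrafilter; all limits in $j$ are taken along it. Let $\cD_\infty$ be the set of vectors represented by sequences of uniformly bounded energy, and let $\cK$ be its closure. Continuous functions of $(P_j,\bar P_j)$ vanishing at infinity map the ultraproduct into $\cK$, and they act non-degenerately on $\cK$. They therefore define commuting self-adjoint operators $P,\bar P\geq0$ on $\cK$, whose vectors of bounded energy are exactly those of $\cD_\infty$.

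The operators in \eqref{scaled} pass to the ultraproduct and define forms $J$, $T$ and $\bar T$ on $\cD_\infty$. The first two are symmetric. The ultraproduct of the operators $J_j[1]=e^{-H_j/2}J_j[1/2]e^{-H_j/2}$ has norm $1$, has range in $\cK$ and vanishes on $\cK^\perp$. Hence
\begin{equation}\label{nonzero}
J\neq0\quad\text{as a form on }\cD_\infty .
\end{equation}
The first two bounds in \eqref{scaled} do not depend on $b$. Thus, for $A\in\{J,T\}$ with spin $s\in\{1,2\}$,
\begin{equation}\label{chiralbound}
\|e^{-aP}Ae^{-aP}\|\leq Ca^{-s}\quad\text{for all }a>0 .
\end{equation}
Set $\sA(z)=e^{-zP}Ae^{zP}$, whose adjoint form is $\sA(-\bar z)$. By \eqref{chiralbound}, for $\Psi,\Psi'\in\cD_\infty$ and $A_i\in\{J,T\}$, the function
\begin{equation}\label{W}
W_{A_1\dots A_n}(z_1,\dots,z_n)=\langle\Psi',\sA_1(z_1)\cdots\sA_n(z_n)\Psi\rangle
\end{equation}
is well defined and holomorphic for $\Re z_1<\dots<\Re z_n$. If also $\Re z_1>0$, then $\sA_1(z_1)\cdots\sA_n(z_n)\Psi$ is a vector of $\cK$.

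\begin{proposition}\label{prop_chiral}
The functions \eqref{W} extend holomorphically to all configurations of distinct points. The extensions are invariant under permutations of the pairs $(A_i,z_i)$. For $z_i\in B(0,R)$, they satisfy
\begin{equation}\label{Wbound}
|W_{A_1\dots A_n}(z_1,\dots,z_n)|\leq Ce^{CR}\prod_id_i^{-s_i},
\end{equation}
where $C=C(n,\Psi,\Psi')$. Moreover, the coefficient of $(z-z_1)^{-2}$ in the Laurent expansion of $W_{TJA_2\dots A_n}(z,z_1,\dots,z_n)$ at $z=z_1$ is $W_{JA_2\dots A_n}(z_1,\dots,z_n)$.
\end{proposition}

\begin{proof}
Call a configuration \emph{generic} if its points have distinct real parts. Define $W$ on generic configurations by putting the factors in \eqref{W} in order. Represent $\Psi$ and $\Psi'$ by bounded sequences of energy at most $E$. For $\lambda\in(0,1]$ and arbitrary distinct points, set
\[
W^{j,\lambda}(z)=\Big\langle U(\log\lambda)\Psi'_j,\ \prod_i\lambda^{|s_i|}A_{i,j}(\lambda z_i)\ U(\log\lambda)\Psi_j\Big\rangle ,
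\]
where the product is a product of random variables. In this definition we also allow $A_i=\bar T$. The boosted vectors have energy at most $E/\lambda$, and the points lie in $B(0,\lambda R)$. So, by Proposition \ref{prop_local}, $W^{j,\lambda}$ satisfies \eqref{Wbound} with a constant independent of $j$ and $\lambda$, as soon as $j\lambda\min_id_i\geq C_n$.

By \eqref{covariance}, conjugation by the boost turns the $i$-th factor into
\[
\lambda^{|s_i|-s_i}\,e^{-z_iP-\lambda^2\bar z_i\bar P}A_{i,j}\,e^{z_iP+\lambda^2\bar z_i\bar P}.
\]
At a generic configuration we may compose these factors, so $\lim_jW^{j,\lambda}$ is given by the same expression in $\cK$. Now let $\lambda\to0$. If all $A_i\in\{J,T\}$, then \eqref{chiralbound} and the strong continuity of the semigroup of $\bar P$ show that the limit is $W$.

If exactly one factor is $\bar T$, the limit is $0$. Indeed, $\lambda^4\bar T[a,\lambda^2a]$ is bounded by \eqref{scaled}, and its matrix elements on $\cD_\infty$ are $O(\lambda^4)$. It therefore tends weakly to $0$, while the vectors on either side of it converge in norm. Since the semigroups are analytic, all these limits are uniform on compact sets of generic configurations.

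We next extend $W$. Let $f^{j,\lambda}(w;z)$ be the entire function of Lemma \ref{lem_entire} whose value at $w=0$ is $W^{j,\lambda}(z)$. Let $f(w;z)$ be its limit in $j$ and then as $\lambda\to0$, the latter also along an ultrafilter. Proposition \ref{prop_local}, applied to rotated points and boosted vectors, gives bounds that are locally uniform in $(w,z)$. Hence $f$ is locally bounded, and it is entire in $w$. Moreover,
\[
f(i\alpha;z)=e^{i\alpha\sum_is_i}W(e^{i\alpha}z)\quad\text{whenever }e^{i\alpha}z\text{ is generic}.
\]
Given any configuration of distinct points, choose a small ball $O$ around it and an interval of angles $\alpha$ for which all of $e^{i\alpha}O$ is generic. The map $w\mapsto f(w;\cdot)$ is entire with values in the Banach space of bounded functions on $O$. On a segment, it takes values in the closed subspace of holomorphic functions. It therefore does so for every $w$. Thus $f(0;\cdot)$ is the required extension. It inherits the symmetry and \eqref{Wbound} from $W^{j,\lambda}$.

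For the last statement, we may assume by analyticity that $(z_1,\dots,z_n)$ is generic. Let $\omega=\varrho e^{i\alpha}$ with $\varrho$ small. For fixed $\lambda$ and large $j$, Proposition \ref{prop_T}(iii) gives
\[
\frac1{2\pi}\int_0^{2\pi}\Big(\omega^2W^{j,\lambda}_{TJ\dots}-\bar\omega^2W^{j,\lambda}_{\bar TJ\dots}\Big)(z_1+\omega,z_1,\dots,z_n)\,d\alpha=W^{j,\lambda}_{J\dots}(z_1,\dots,z_n).
\]
The integrand is uniformly bounded, and it converges locally uniformly away from finitely many angles. In the limit the second term vanishes, and the first term gives the stated Laurent coefficient.
\end{proof}

\subsection{The leading singularities}

By \eqref{Wbound}, $W$ is meromorphic, with a pole of order at most $s_i+s_k$ along $z_i=z_k$. Define forms $Z$ and $Q$ on $\cD_\infty$ by
\[
\langle\Psi',Z\Psi\rangle=(z-w)^2W_{JJ}(z,w)\big|_{z=w=0},\qquad\langle\Psi',Q\Psi\rangle=(z-w)^3W_{TJ}(z,w)\big|_{z=w=0}.
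\]
Take $z=-a$ and $w=a$ with $a\downarrow0$. Then \eqref{chiralbound} shows that $Z$ and $Q$ extend to bounded operators on $\cK$, and that $Z\geq0$. The values of the same functions at other points $z=w$ are the matrix elements of $Z(w)=e^{-wP}Ze^{wP}$ and $Q(w)=e^{-wP}Qe^{wP}$.

We will use the following weak limits, for $\Psi\in\cD_\infty$ and $0<\Re z<\Re w$. As $a\downarrow0$,
\begin{gather}
a^2\,\sJ(w-a)\sJ(w)\Psi\rightharpoonup Z(w)\Psi,\qquad(-a)^3\,\sT(w-a)\sJ(w)\Psi\rightharpoonup Q(w)\Psi,\label{weak1}\\
a\,\sJ(az)\Psi\rightharpoonup0,\qquad a^2\,\sT(az)\Psi\rightharpoonup0,\qquad a^2\,\sJ(az)\sJ(aw)\Psi\rightharpoonup(z-w)^{-2}Z\Psi.\label{weak2}
\end{gather}
In each case the vectors are bounded by \eqref{chiralbound}, and they converge when tested against $\cD_\infty$.

\begin{claim}\label{claim_Z}
The operator $Z$ is not zero.
\end{claim}

Next, fix a unit vector $\Psi=\Psi'\in\cD_\infty$. For $n\geq2$, set
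\[
S_{A_1\dots A_n}(z)=\lim_{a\to0}a^{\sum_is_i}W_{A_1\dots A_n}(az).
\]
By \eqref{Wbound}, the expression on the right is a bounded holomorphic function of $a$ in a punctured disc. Hence the limit exists, locally uniformly in $z$. It is homogeneous of degree $-\sum_is_i$, it has the same symmetry as $W$, and
\begin{equation}\label{Sbound}
|S_{A_1\dots A_n}(z)|\leq C\prod_i\Big(\min_{k\neq i}|z_i-z_k|\Big)^{-s_i}.
\end{equation}

\begin{claim}\label{claim_S}
Write $z_{ik}=z_i-z_k$ and $\zeta=\langle\Psi,Z\Psi\rangle$. For some $c\in[0,1-\kappa]$,
\begin{gather*}
S_{TT}(z_1,z_2)=\frac{c}{2z_{12}^4},\qquad S_{TJJ}(z,z_1,z_2)=\frac{\zeta}{(z-z_1)^2(z-z_2)^2},\\
S_{JJJJ}(z_1,\dots,z_4)=\|Z\Psi\|^2\bigg(\frac1{z_{12}^2z_{34}^2}+\frac1{z_{13}^2z_{24}^2}+\frac1{z_{14}^2z_{23}^2}\bigg).
\end{gather*}
\end{claim}

We first derive the contradiction from these two claims.

\begin{proof}[Proof of Theorem \ref{thm_gap}]
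For $a,\epsilon>0$, consider the vectors
\[
\xi_a=a^2\,\sT(a)\Psi,\qquad\xi_a'=a^2\,\sJ(a)\sJ((1+\epsilon)a)\Psi-\epsilon^{-2}Z\Psi .
\]
By Claim \ref{claim_S} and \eqref{weak2}, as $a\downarrow0$,
\[
\|\xi_a\|^2\to\frac c{32},\qquad\langle\xi_a,\xi'_a\rangle\to\frac{\zeta}{4(2+\epsilon)^2},\qquad\|\xi_a'\|^2\to\|Z\Psi\|^2\bigg(\frac1{(2+\epsilon)^4}+\frac1{4(2+2\epsilon)^2}\bigg).
\]
Apply the Cauchy--Schwarz inequality and let $\epsilon\to0$. We obtain
\[
\langle\Psi,Z\Psi\rangle^2\leq c\,\|Z\Psi\|^2\leq(1-\kappa)\|Z\|^2 .
\]
Since $Z\geq0$, the supremum of the left-hand side over unit vectors $\Psi\in\cD_\infty$ is $\|Z\|^2$. Hence $Z=0$, which contradicts Claim \ref{claim_Z}.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim_Z}]
Suppose that $Z=0$, and take $\Psi'=\Psi\in\cD_\infty$. The entire function $(z-w)^2W_{JJ}(z,w)$ is symmetric and vanishes on the diagonal, so it vanishes there to second order. Thus $W_{JJ}$ is entire. We have $\langle\sJ(a)\Psi,\sJ(a')\Psi\rangle=W_{JJ}(-a,a')$, so $\sJ(a)\Psi$ converges in norm to some $\xi\in\cK$ as $a\downarrow0$. By \eqref{weak2},
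\[
a^2W_{TJ}(-a,0)=\langle a^2\,\sT(a)\Psi,\xi\rangle\to0 .
\]
Hence $W_{TJ}(z,0)$ has at most a simple pole at $z=0$. By Proposition \ref{prop_chiral}, its coefficient of $z^{-2}$ is $\langle\Psi,J\Psi\rangle$. So $\langle\Psi,J\Psi\rangle=0$ for all $\Psi\in\cD_\infty$, which contradicts \eqref{nonzero}.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim_S}]
The functions $z_{12}^2W_{JJ}$ and $z_{12}^4W_{TT}$ are entire. Hence $S_{JJ}=\zeta/z_{12}^2$ and $S_{TT}=c/(2z_{12}^4)$, with
\[
\frac c2=\lim_{a\downarrow0}(2a)^4\|\sT(a)\Psi\|^2 .
\]
In the rescaled units, Proposition \ref{prop_c} requires $ab\geq\ell_j^{-2}$ and a vector in the subspace $\{aP+\bar P/(a\ell_j^2)\leq\eta\}$. For small $a$ and any $b>0$, it therefore applies to $e^{aP}\Psi_j$ when $j$ is large. Taking the limit in $j$, then $b\to0$, and then $a\to0$, we get $c\leq1-\kappa$.

We now compute the leading poles of the other two functions. To do so, we place the two colliding points in the right half-plane and the remaining points in the left half-plane. The resulting identities extend to all configurations by analyticity. By \eqref{weak1}, if $\Re z_4<\Re z_3<0<\Re z_2$, the coefficient of $z_{12}^{-2}$ in $W_{JJJJ}$ at $z_1=z_2$ is
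\[
\langle\sJ(-\bar z_3)\sJ(-\bar z_4)\Psi,\,Z(z_2)\Psi\rangle .
\]
Scale all points by $a$ and multiply by $a^2$. The vector on the left converges weakly by \eqref{weak2}, and $Z(az_2)\Psi\to Z\Psi$ in norm. So the corresponding coefficient of $S_{JJJJ}$ is $\|Z\Psi\|^2/z_{34}^2$.

Similarly, the triple pole of $W_{TJJ}(z,z_1,z_2)$ at $z=z_1$ and its double pole at $z_1=z_2$ have coefficients
\[
\langle\sJ(-\bar z_2)\Psi,Q(z_1)\Psi\rangle\quad\text{and}\quad\langle\sT(-\bar z)\Psi,Z(z_2)\Psi\rangle .
\]
By \eqref{weak2}, both vanish in the scaling limit. Thus $S_{TJJ}$ has no triple pole at $z=z_1$ or, by symmetry, at $z=z_2$. It has no double pole at $z_1=z_2$.

The difference between $S_{JJJJ}$ and the claimed expression has at most simple poles. It is symmetric, so it has no poles at all. By \eqref{Sbound} it tends to $0$ as $z_1\to\infty$, and hence it vanishes.

Finally, by Proposition \ref{prop_chiral}, the double poles of $S_{TJJ}$ at $z=z_1$ and $z=z_2$ have coefficient $\zeta/z_{12}^2$. By \eqref{Sbound}, $S_{TJJ}=O(|z|^{-2})$ as $z\to\infty$. Therefore
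\[
S_{TJJ}(z,z_1,z_2)=\frac{\zeta}{(z-z_1)^2(z-z_2)^2}+\frac{\gamma(z_1,z_2)}{(z-z_1)(z-z_2)}
\]
for some function $\gamma$. There is no double pole at $z_1=z_2$, so $z_{12}\gamma$ is entire. It is also homogeneous of degree $-1$, and so $\gamma=0$.
\end{proof}

\section{Mixing and its consequences}

We can now prove the results stated in the introduction.

\subsection{Polynomial mixing}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Set $\delta=\log2/\log K\in(0,1]$. Let $J$ be a bounded observable of spin $1$ supported in $B(0,r)$, with $r\geq1$. Write it as a combination of the $\theta$-invariant observables $J+\theta J$ and $i(J-\theta J)$. Iterating Theorem \ref{thm_gap}, and using Lemma \ref{lem_spin} between the scales $K^nr$, we get
\begin{equation}\label{Jdecay}
\|J[t]\|\leq C(r/t)^{1+\delta}\|J\|_\infty\quad\text{for }t\geq r .
\end{equation}

To prove \eqref{main}, we may assume that $z=0$, $\HH=\{\Re z<-t\}$, $\|F\|_\infty=1$ and $t\geq4r$. Let $\Pi$ be the orthogonal projection onto the kernel of $H$. We first show that
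\begin{equation}\label{vector}
\|(1-\Pi)[\tau_tF]\|\leq C(r/t)^\delta .
\end{equation}
Let $F_s$ be the component of $F$ of spin $s$. It is bounded by $1$ and supported in $B(0,r)$. By Lemmas \ref{lem_bounded} and \ref{lem_spin}, $\|[\tau_tF_s]\|\leq\|F_s[t]\|\leq(r/t)^{|s|}$. Summing over $s\neq0$ gives $\|[\tau_t(F-F_0)]\|\leq Cr/t$. Next, set
\[
\tilde F=\int\rho_r(z)\,\tau_zF_0\,dz,\qquad J=\int\partial\rho_r(z)\,\tau_zF_0\,dz .
\]
For $|z|\leq r$, the spectral theorem gives $\|(e^{-zP-\bar z\bar P}-1)e^{-(t-r)H}\|\leq Cr/t$. Hence $\|[\tau_t(F_0-\tilde F)]\|\leq Cr/t$.

The observable $J$ has spin $1$, is supported in $B(0,2r)$ and is bounded by $C/r$. Integration by parts in $z$ gives $[\tau_tJ]=P[\tau_t\tilde F]$. Thus \eqref{Jdecay} yields $\|P[\tau_t\tilde F]\|\leq Ct^{-1}(r/t)^\delta$. The same bound holds with $\bar P$ in place of $P$, because the reflection $z\mapsto\bar z$ acts unitarily on $\cH$ and exchanges these two operators. Therefore
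\[
\|(1-\Pi)[\tau_t\tilde F]\|\leq\int_t^\infty\|H[\tau_u\tilde F]\|\,du\leq C(r/t)^\delta,
\]
and \eqref{vector} follows.

By the mean ergodic theorem, the averages of $\tau_uF$ over $u\in[0,L]$ and over $u\in[-L,0]$ converge in $L^2(\nu)$ to the same limit $F_\infty$ as $L\to\infty$. In particular, $F_\infty$ is $\cF(\HH)$-measurable, up to null sets. For $Y\in L^2(\nu)$ supported in $\HH$ and $u\geq0$, we have $\EE[Y\tau_uF]=\langle[\theta\tau_tY],e^{-uH}[\tau_tF]\rangle$. Averaging over $u$, we obtain
\begin{equation}\label{Finfty}
\EE[YF_\infty]=\langle[\theta\tau_tY],\Pi[\tau_tF]\rangle .
\end{equation}
Together with \eqref{vector}, this gives $|\EE[Y(F-F_\infty)]|\leq C(r/t)^\delta\|Y\|_{L^2(\nu)}$.

It remains to check that $F_\infty=\EE[F\mid\cI]$, that is, that $F_\infty$ is also invariant under vertical translations. Apply \eqref{Finfty} to $F-\tau_{iy}F$, with $t$ large. The right-hand side vanishes, because $P=\bar P=0$ on the kernel of $H$. Taking for $Y$ the complex conjugate of $F_\infty-\tau_{iy}F_\infty$, we conclude that $F_\infty=\tau_{iy}F_\infty$. This proves \eqref{main}, and \eqref{main_events} follows by taking $F$ to be the indicator of $E$.
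\end{proof}

\subsection{Correlations, limits of phases and level loops}

\begin{proof}[Proof of Corollary \ref{cor_power}]
Let $F\in L^4(\nu)$ be supported in $B(0,r)$, with $r\geq1$. Let $Y\in L^2(\nu)$ be supported in a half-plane at distance $t\geq r$ from $0$. Truncate $F$ at height $\Lambda\|F\|_4$. The remainder has $L^2$ norm at most $\|F\|_4/\Lambda$. With $\Lambda=(t/r)^{\delta/2}$, Theorem \ref{thm_main} gives
\[
|\operatorname{Cov}(F,Y)|\leq C(r/t)^{\delta/2}\|F\|_4\|Y\|_2 .
\]
By (A2) and \eqref{wickbound}, smeared Wick powers are bounded in $L^4(\nu)$ uniformly over states.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_closed}]
Let $F$ and $Y$ be cylinder observables with values in $[0,1]$, supported in $B(z,r)$ and $\HH$ respectively. The bound $|\operatorname{Cov}(F,Y)|\leq C(r/t)^\delta$ passes to the limit. Such observables approximate indicators in $L^2$, so \eqref{main_events} holds for the limit. It implies mixing under translations, and hence ergodicity.
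\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_loops}]
The field $h^B$ is determined by the variables $h(\Delta f)$, $f\in C_c^\infty(B)$, and it determines $\Gamma_B$ \cite{ASW}. So $\Gamma_B$ is $\cF(B)$-measurable, and (i) is a case of \eqref{main_events}.

For (ii), set $\epsilon=\|F-\tau_rF\|_{L^2(\nu)}$. For every integer $n\geq2$,
\[
\operatorname{Var}(F)=\frac12\|F-\tau_{nr}F\|_{L^2(\nu)}^2+\operatorname{Cov}(F,\tau_{nr}F)\leq\frac12n^2\epsilon^2+Cn^{-\delta}.
\]
Optimizing over $n$ gives the result.
\end{proof}

\section{Appendix}

Here we prove Proposition \ref{prop_T}. We write $\|\cdot\|_q$ for the norm of $L^q(\mu)$, with $q<\infty$ arbitrary. Constants may depend on $q$, and they are uniform over $V\in\cV$.

For $r\leq1/8$, let $K_r=G-\rho_r*G$. This function has compact support in $B(0,r)$, and it satisfies $-\Delta K_r=\delta_0-\rho_r$ and $|\partial K_r(y)|\leq C/|y|$. By scaling, for every integer $l\geq1$,
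\begin{equation}\label{Kbounds}
\|K_r^l\|_{L^{3/2}}\leq C_lr^{4/3},\qquad\|\nabla(K_r^l)\|_{L^{3/2}}\leq C_lr^{1/3}.
\end{equation}
The following identity trades fields at small scales for fields at scale $r$.

\begin{lemma}\label{lem_reduce}
Let $f=\sum_{i=1}^nx_if_i$ with $f_i\in C_c^\infty$, and set $g=\rho_r*f$ and $k=K_r*f$. For cylinder $X$, as formal power series in the variables $x_i$,
\begin{equation}\label{reduce}
\EE\big[\wick{e^{h(f)}}X\big]=\EE\big[\wick{e^{h(g)}}\,e^{-\mathcal U(k)}X(h+k)\big],\qquad\text{where }\ \mathcal U(k)=\sum_{l=1}^d\frac1{l!}\wick{V^{(l)}}(k^l).
\end{equation}
\end{lemma}

\begin{proof}
By mollification, (A3) extends to products of cylinder observables and smeared Wick powers, with $D_k\wick{W}(k')=\wick{W'}(kk')$. Let $F=\wick{e^{h(f)}}X$ and
\[
Y_u=F(h+uk)\exp\Big(-u\,h(-\Delta k)-\frac{u^2}2\int k(-\Delta k)-\mathcal U(uk)\Big).
\]
Then $\partial_uY_u=D_kY_u-(h(-\Delta k)+\wick{V'}(k))Y_u$. By (A3), $\EE[Y_1]=\EE[Y_0]$ at every order in the $x_i$. Since $-\Delta k=f-g$ and $k=G*(f-g)$, this is \eqref{reduce}.
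\end{proof}

Consider the coefficient of $x_1\cdots x_n$ in \eqref{reduce}. On the left, it is $\EE[\wick{h(f_1)\cdots h(f_n)}X]$. On the right, it is the expectation of a finite sum of products. With $g_i=\rho_r*f_i$ and $k_i=K_r*f_i$, each product consists of
\begin{itemize}
\item a Wick product of some of the $h(g_i)$;
\item factors $-\wick{V^{(|B|)}}(\prod_{i\in B}k_i)$, for disjoint non-empty sets $B$ of the other indices;
\item the derivative of $X$ in the directions of the remaining $k_i$.
\end{itemize}
By \eqref{wickbound}, this expression is continuous in the $g_i\in C_c^\infty$ and in the products $\prod_{i\in B}k_i\in L^{3/2}$. It thus extends to the case where the $f_i$ are Dirac masses, and at most one of them may be replaced by a first derivative of a Dirac mass. If $X$ is supported away from the supports of the $k_i$, it equals $\EE[\mathcal R_r(f_1,\dots,f_n)X]$, where $\mathcal R_r(f_1,\dots,f_n)$ is the coefficient of $x_1\cdots x_n$ in $\wick{e^{h(g)}}e^{-\mathcal U(k)}$.

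\begin{proof}[Proof of Proposition \ref{prop_T}]
\emph{Construction and proof of (i).} For a polynomial $W$, let $W_r(y)$ be the observable obtained by replacing each monomial of degree $l$ by $\mathcal R_r(\delta_y,\dots,\delta_y)$, with $l$ arguments. By \eqref{wickbound} and \eqref{Kbounds}, the map $y\mapsto W_r(y)$ is $C^1$ with values in $L^q(\mu)$, and for $\deg W\leq d$,
\begin{equation}\label{Wr}
\|W_r(y)-\wick{W(h_r(y))}\|_q\leq Cr,\qquad\|\nabla_yW_r(y)\|_q\leq Cr^{-1}|\log r|^d .
\end{equation}
In the same way, for every cylinder $X$, Lemma \ref{lem_reduce} shows that
\[
\langle W(y);X\rangle:=\lim_{\epsilon\to0}\EE[\wick{W(h_\epsilon(y))}X]
\]
exists, locally uniformly in $y$, and is $C^1$ in $y$. It equals $\EE[W_r(y)X]$ if $X$ is supported outside $B(y,r)$. Moreover, $\EE[\wick{W}(k)X]=\int k(y)\langle W(y);X\rangle\,dy$. We define $\Theta_r=W_r(0)$ and $\langle\Theta(y);X\rangle=\langle W(y);X\rangle$ for $W=\pi V+V''/8$.

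Next, take $f_1=f_2=-\partial\rho_\epsilon$, so that $h(f_i)=\partial h_\epsilon(0)$. By rotational symmetry, the Wick squares of $h(f_1)$ and $h(g_1)$ are their ordinary squares. With $k_\epsilon=-\partial K_r*\rho_\epsilon$, we get
\[
\mathcal R_r(f_1,f_2)=\big(h(g_1)-\wick{V'}(k_\epsilon)\big)^2-\wick{V''}(k_\epsilon^2).
\]
As $\epsilon\to0$, $k_\epsilon\to k_0=-\partial K_r$ in $L^{7/4}$ and pointwise away from $0$. Hence, for any cylinder $X$, all the terms given by Lemma \ref{lem_reduce} converge, except possibly $\EE[\wick{V''}(k_\epsilon^2)X]$. But $\int k_\epsilon^2=0$ by rotational symmetry, so this term equals
\[
\int k_\epsilon(y)^2\big(\langle V''(y);X\rangle-\langle V''(0);X\rangle\big)dy .
\]
Since $|k_\epsilon(y)|\leq C/|y|$, it converges by dominated convergence. Thus
\[
\langle T(z);X\rangle:=-2\pi\lim_{\epsilon\to0}\EE[(\partial h_\epsilon(z))^2X]
\]
exists, locally uniformly in $z$. If $X$ is supported outside $B(z,2r)$, it equals $\EE[T_r(z)X]$, where
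\[
T_r=-2\pi\big(\partial h_r(0)-\wick{V'}(k_0)\big)^2+2\pi\int k_0(y)^2\big(V''_r(y)-V''_r(0)\big)dy .
\]

The supports, the spins and the $\theta$-invariance can be read off from these formulas. We have $\|\partial h_r(0)\|_q\leq C/r$, so \eqref{wickbound}, \eqref{Kbounds} and \eqref{Wr} give
\begin{equation}\label{Tr}
\|T_r+2\pi(\partial h_r(0))^2\|_q\leq Cr^{-2/3}.
\end{equation}
The limits $\langle T(z);X\rangle$ and $\langle\Theta(z);X\rangle$ do not depend on $r$, and hence neither do the forms of $T_r$ and $\Theta_r$. The bounds in (i) follow from Lemma \ref{lem_bounded}(ii).

\medskip
\emph{Proof of (ii) and (iii).} Apply (A3) with $k=\rho_\epsilon(\cdot-z)$ to the observable $\partial h_\epsilon(z)X$. By symmetry, $D_k\partial h_\epsilon(z)=0$. Also, $\partial h_\epsilon\,\Delta h_\epsilon=2\bar\partial((\partial h_\epsilon)^2)$. Therefore
\begin{equation}\label{SD}
-2\bar\partial\,\EE[(\partial h_\epsilon(z))^2X]+\EE\big[\partial h_\epsilon(z)\,\wick{V'}(\rho_\epsilon(\cdot-z))X\big]=\EE[\partial h_\epsilon(z)\,(\rho_\epsilon*DX)(z)].
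\end{equation}
Let $m_\epsilon(y)$ be the mass that $\rho_\epsilon$ gives to $B(0,|y|)$. The Wick contraction of $\partial h_\epsilon(z)$ with $h(z+y)$ is $m_\epsilon(y)/(4\pi y)$. So the second term in \eqref{SD} equals
\[
\int\rho_\epsilon(y)\big\langle\wick{\partial h_\epsilon(z)V'(h(z+y))};X\big\rangle dy+\int\rho_\epsilon(y)\frac{m_\epsilon(y)}{4\pi y}\langle V''(z+y);X\rangle\,dy ,
\]
where the first bracket is again defined by the right-hand side of \eqref{reduce}.

For $|y|\leq\epsilon\to0$, the kernels $k_\epsilon K_r(\cdot-y)^l$ converge in $L^{3/2}$ to $k_0K_r^l$. The first bracket thus converges to the expression in which one Dirac mass $\delta_z$ is replaced by $\partial_z\delta_z$. By multilinearity and symmetry, this is $\partial\langle V(z);X\rangle$. In the second integral, expand the bracket to first order in $y$. Only the term proportional to $y$ survives the angular integration, and $\int\rho_\epsilon m_\epsilon=1/2$. So this integral converges to $\frac1{8\pi}\partial\langle V''(z);X\rangle$. We conclude that, as distributions in $z$,
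\begin{equation}\label{Ward}
\bar\partial\langle T(z);X\rangle+\partial\langle\Theta(z);X\rangle=\pi\,\EE[\partial h(z)\,DX(z)].
\end{equation}

For $X=\theta Y'\cdot Y$ with $Y,Y'$ supported far to the right, the right-hand side vanishes near $z=0$. By density and the formula for the form of a translate, this gives (ii).

For (iii), first let $A$ and $X$ be cylinder observables with the stated supports. Let $\chi(z)=\chi_0(|z|)$ be smooth, equal to $1$ for $|z|\leq\varrho-1/2$ and to $0$ for $|z|\geq\varrho+1/2$. Test \eqref{Ward} for the observable $AX$ against $z\chi/\pi$. Test the conjugate identity, which involves $\bar T$, against $\bar z\chi/\pi$, and subtract. The terms containing $\Theta$ cancel, since $\partial(z\chi)=\bar\partial(\bar z\chi)$. We are left with
\[
-\frac1{2\pi}\int\frac{\chi_0'(|z|)}{|z|}\,\EE\big[(z^2T(z)-\bar z^2\bar T(z))AX\big]dz=-i\frac d{d\beta}\EE[R_\beta A\cdot X]\Big|_{\beta=0}.
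\]
Apply this identity to $R_\alpha A$, and average over $\alpha$ against $e^{-is\alpha}$. This replaces $A$ on the left by its component $A_s$ of spin $s$, and it replaces the right-hand side by $s\,\EE[A_sX]$. In this form, the identity extends by density to $A\in L^4(\nu)$ and $X\in L^2(\nu)$. Letting $-\chi_0'$ tend to the Dirac mass at $\varrho$ proves (iii).

\medskip
\emph{Proof of (iv).} Let $r=t/2$, and let $f_\pm$ be the test functions such that $h(f_\pm)=2t\,\partial h_r(\pm t)$. Their supports are disjoint, so their Wick contraction is exactly $-1/(4\pi)$. By \eqref{Tr} and Wick's theorem,
\[
(2t)^4T_r(-t)T_r(t)=\frac12-4\pi\,\wick{h(f_-)h(f_+)}+4\pi^2\,\wick{h(f_-)^2h(f_+)^2}+O(t^{4/3})\quad\text{in }L^q(\mu).
\]
The two Wick products define the same forms as $\mathcal R_{\sqrt t}(f_-,f_+)$ and $\mathcal R_{\sqrt t}(f_-,f_-,f_+,f_+)$. At scale $\sqrt t$, we have $\|h(g_\pm)\|_q\leq C\sqrt t$, and the contractions of the $h(g_\pm)$ are $O(t)$. The kernels $k_\pm$ are bounded by a constant and supported in a disc of radius $O(\sqrt t)$. By \eqref{wickbound}, both representatives therefore tend to $0$ in $L^q(\mu)$. Lemma \ref{lem_bounded}(ii) now gives the first limit in (iv).

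For the second limit, let $W=\pi V+V''/8$. By \eqref{Wr} and Wick's theorem,
\[
\Theta_r(-t)\Theta_r(t)=\sum_{l=0}^d\frac{G(2t)^l}{l!}\wick{W^{(l)}(h_r(-t))\,W^{(l)}(h_r(t))}+o(1)\quad\text{in }L^q(\mu).
\]
The term $l=d$ is the constant $d!\,(\pi v_d)^2G(2t)^d$. Replace the other Wick products by their representatives $\mathcal R_{1/8}$. These are bounded in $L^q(\mu)$ uniformly in $t$, because the kernels $K_{1/8}*\rho_r(\cdot\mp t)$ are bounded in $L^{q'}$ for every $q'<\infty$. After division by $G(2t)^d$, the terms with $l<d$ thus tend to $0$, and Lemma \ref{lem_bounded}(ii) completes the proof.
\end{proof}

\end{document}
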